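# The cross-validated Lasso is minimax rate-optimal in linear, logistic and Cox regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Lasso with its penalty chosen by $K$-fold cross-validation and then refitted on the full sample. For sub-Gaussian designs, we prove that it attains the minimax rates $\sqrt{s\log(ep/s)/n}$ in $\ell_2$ and $s\sqrt{\log(ep/s)/n}$ in $\ell_1$. This holds in linear regression, logistic regression and the Cox model with time-dependent covariates. The candidate penalties may be arbitrarily small. In the isotropic Gaussian linear model with strong signals, we also find the exact asymptotics. The squared error is $K/(K-1)$ times the minimax value, and exact support recovery has a phase transition at $s=p^{1/K}$.

## 1. Introduction

Huang, Sun, Ying, Yu and Zhang [1] proved the $\ell_2$ rate $\sqrt{s\log p/n}$ for the Lasso in the Cox model. They used a theoretical penalty that dominates the score, and they required $s^2\log p/n$ to be small. They left open the performance of the cross-validated Lasso, calling it "an interesting and challenging problem in and of itself even in the simpler linear regression model".

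**Previous results.** The strongest result I know is that of Chetverikov, Liao and Chernozhukov [2], for linear regression. With Gaussian noise, they prove
$$\|\hat\beta-\beta^*\|_2=O_P\Big(\sqrt{s\log p/n}\,\sqrt{\log(pn)}\Big).$$
Their bounds on the $\ell_1$ error and the model size also lose logarithmic factors. For bounded covariates, their growth condition is $s\log^4p\lesssim n^{1-c}$.

Chetverikov and Sørensen [3] report that they know of no such bounds outside linear regression, and they propose a different tuning rule. Other work treats subsample fits [4], restricted candidate sets [5], a modified procedure [6], or Gaussian designs with $p\asymp n$ [7]. Optimal rates and sharp thresholds are known in linear regression for deterministic penalties [8, 9, 10].

**What is new.**

- In linear regression, we remove all the logarithmic losses, assuming only five moments of the noise.
- We obtain the same optimal rates for logistic and Cox regression. For the Cox model, this also replaces the condition $s^2\log p\ll n$ of [1] by one that is nearly linear in $s$.
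- In the Gaussian model, we determine the selected penalty, the exact error and the threshold for support recovery.

The main obstacle is that the cross-validated penalty need not dominate the score. We show that it cannot fall a fixed fraction below the noise threshold of the *training* sample. That threshold is $\sqrt{K/(K-1)}$ times the threshold of the full sample, so the refit has a strict margin.

## 2. Setting and results

A random vector $U$ is *$B$-sub-Gaussian* if $\|v^\top U\|_{\psi_2}\le B$ for all unit vectors $v$. It need not be centered. Fix $B\ge6$. We observe i.i.d. $O_1,\dots,O_n$ from one of three models. The loss on a subsample $I$ is denoted by $\ell_I$.

**Linear and logistic models.** Here $O=(Z,y)$, where $Z\in\mathbb R^p$ is $B$-sub-Gaussian and $EZZ^\top\succeq B^{-1}\mathrm{Id}$. Put
$$\ell_I(\beta)=\frac1{|I|}\sum_{i\in I}\{\phi(Z_i^\top\beta)-y_iZ_i^\top\beta\},\qquad \varepsilon=y-\phi'(Z^\top\beta^*),\qquad \Gamma=E[\varepsilon^2ZZ^\top].$$

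- In the linear model, $\phi(t)=t^2/2$. We assume $E[Z\varepsilon]=0$, $E|\varepsilon|^5\le B$ and $\Gamma\succeq B^{-1}\mathrm{Id}$.
- In the logistic model, $\phi(t)=\log(1+e^t)$. We assume $y\in\{0,1\}$, $E[\varepsilon\mid Z]=0$ and $\|\beta^*\|_2\le B$.

Set $J=1$ in these two models.

**Cox model.** Here $O=(N,Y,Z)$ is a process on $[0,\tau]$. The at-risk indicator $Y$ is predictable and nonincreasing, and $Z$ is predictable. The counting process $N$ has at most one jump. Its compensator is $\int\omega\,d\Lambda_0$, where $\Lambda_0$ is continuous and
$$\omega(t)=Y(t)e^{\theta(t)},\qquad \theta(t)=Z(t)^\top\beta^*.$$
We assume:

- $\|\beta^*\|_2\le B$, $\ B^{-1}\le\Lambda_0(\tau)\le B$ and $P(Y(\tau)=1)\ge B^{-1}$.
- For each $t$, $Z(t)$ is $B$-sub-Gaussian and $\operatorname{Cov}(Z(t)\mid Y(t)=1)\succeq B^{-1}\mathrm{Id}$.
- Each path $\{Z(t):t\le\tau\}$ spans at most $J$ dimensions.

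Baseline covariates have $J=1$. Covariates updated at most $J-1$ times, possibly at random times, also qualify. The number $J$ may grow with $n$. The loss is
$$\ell_I(\beta)=-\frac1{|I|}\sum_{i\in I}\int_0^\tau\Big\{Z_i^\top\beta-\log\sum_{l\in I}Y_le^{Z_l^\top\beta}\Big\}\,dN_i .$$
Put $\bar z(t)=E[\omega Z]/E\omega$ and $\Gamma=\int E[\omega(Z-\bar z)(Z-\bar z)^\top]\,d\Lambda_0$.

**The estimator.** For $\lambda>0$, let $\hat\beta_I(\lambda)$ minimize $\ell_I(\beta)+\lambda\|\beta\|_1$. If there are several minimizers, take a sparsest one, as in [2], by a measurable rule that uses only the sample $I$. Then
$$\|\hat\beta_I(\lambda)\|_0\le Jn. \tag{1}$$
Indeed, the loss depends on $\beta$ through a linear map of rank at most $Jn$. On a larger support, one could move along the kernel of this map, at constant objective value, until a coordinate vanishes.

Fix a partition into folds $I_1,\dots,I_K$ whose sizes differ by at most one. The subscript $-k$ refers to the complement of $I_k$, and no subscript refers to the full sample. Given a deterministic finite grid $\mathcal G\subset(0,\infty)$, let $\hat\lambda\in\mathcal G$ minimize
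$$\sum_k|I_k|\,\ell_{I_k}(\hat\beta_{-k}(\lambda)). \tag{2}$$
The cross-validated Lasso is $\hat\beta=\hat\beta(\hat\lambda)$.

For the Cox model, we also treat the criterion of Verweij and van Houwelingen [11], which is the default in glmnet (see [12]):
$$\sum_k\big\{n\,\ell(\hat\beta_{-k}(\lambda))-(n-|I_k|)\,\ell_{-k}(\hat\beta_{-k}(\lambda))\big\}. \tag{3}$$

For an integer $1\le s\le p$, write
$$L=\log(ep/s),\qquad \lambda_s=\sqrt{L/n},\qquad r=\sqrt{sL/n},\qquad \bar\sigma^2=\max_j\Gamma_{jj}.$$
The score and the Bregman divergence are
$$g_I=-\nabla\ell_I(\beta^*),\qquad D_I(u)=\ell_I(\beta^*+u)-\ell_I(\beta^*)+g_I^\top u\ge0 .$$
In the linear model, $2D$ is the in-sample squared prediction error.

**Theorem 1 (optimal rates).** For every $B$, $K\ge2$ and $\delta>0$, there are $c,C>0$ with the following property. Suppose that:

1. some $s$-sparse $\beta^\circ$ satisfies $\|\beta^\circ-\beta^*\|_2\le r$;
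2. $Js\log^2(ep/s)\le cn$;
3. $|\mathcal G|\le(ep)^B$, and $\mathcal G$ contains a point $\lambda_0\in[3\bar\sigma\lambda_s,B\bar\sigma\lambda_s]$.

Then, in each of the three models, with probability at least $1-\delta$,
$$\|\hat\beta-\beta^*\|_2^2+D(\hat\beta-\beta^*)\le C\,\frac{s\log(ep/s)}n,\qquad \|\hat\beta-\beta^\circ\|_1\le Cs\sqrt{\frac{\log(ep/s)}n}.$$
In the linear and logistic models, also $\|\hat\beta\|_0\le Cs$ on this event. In the Cox model with baseline covariates and $\log n\le BsL$, the same bounds hold for criterion (3).

If $\beta^*$ is $s$-sparse, take $\beta^\circ=\beta^*$. A single wide geometric grid with ratio 2 contains a suitable $\lambda_0$ for every $s$, so the estimator is adaptive.

The rates cannot be improved. For the Cox model, take $Z\sim N(0,\mathrm{Id})$, $\Lambda_0(t)=t$, censoring at $\tau=1$, and $\|\beta^*\|_2\le1$. The covariance assumption holds because $v^\top Z$ has a bounded density given $Y(t)=1$. The Kullback–Leibler divergence of one observation from the null model is
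$$E\int_0^1Y(\theta e^\theta-e^\theta+1)\,dt\le C\|\beta^*\|_2^2 .$$
For $s\le p/2$, apply Fano's lemma to a sparse Varshamov–Gilbert packing with entries in $\{0,c\lambda_s\}$. This gives minimax lower bounds of order $r$ in $\ell_2$ and $\sqrt s\,r$ in $\ell_1$. The same standard argument applies to the other two models.

Define the noise threshold $q$ by
$$\Psi(a)=\sum_{j=1}^pe^{-a^2/(2\Gamma_{jj})}\quad(a\ge0),\qquad \Psi(q)=s,$$
and put $\lambda_K=\sqrt{K/(K-1)}\;q/\sqrt n$.

**Theorem 2 (the margin).** Under conditions 1 and 3, suppose $JsL^2/n\to0$ and $p/s\to\infty$. Then $\hat\lambda\ge(1-o_P(1))\lambda_K$.

This bound is sharp.

**Theorem 3 (exact asymptotics).** Consider the linear model with independent $Z\sim N(0,\mathrm{Id})$ and $\varepsilon\sim N(0,1)$. Let $\beta^*$ have support $S$ of size $s$. Suppose
$$p/s\to\infty,\qquad sL^2/n\to0,\qquad \min_{j\in S}|\beta_j^*|/r\to\infty .$$
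Suppose also that $\log|\mathcal G|=o(\log p)$ and that $\mathcal G$ contains a point $(x+o(1))\lambda_K$ for each fixed $x>1$. Then $\hat\lambda/\lambda_K\to1$ in probability, and
$$\|\hat\beta-\beta^*\|_2^2=(1+o_P(1))\,\frac K{K-1}\cdot\frac{2s\log(p/s)}n .$$
If $s=p^{\alpha+o(1)}$, then $P(\operatorname{supp}\hat\beta=S)$ tends to $1$ for $\alpha<1/K$ and to $0$ for $\alpha>1/K$.

Here $2s\log(p/s)/n$ is the asymptotic minimax value [13]. The support result contrasts with the case of fixed $p$, where the cross-validated Lasso is not selection consistent [14].

**Scope.** The number of folds is fixed, so leave-one-out is not covered. Condition 2 has one more logarithm than the minimax rate needs for consistency. Our design assumption does not contain those of [1] or [2], which allow designs that are not sub-Gaussian.

## 3. Three properties of the loss

We work along an arbitrary sequence of problems with
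$$\zeta:=JsL^2/n\to0,$$
and prove the bounds in $O_P$ form. This suffices: if Theorem 1 failed, counterexamples with $c=1/j$ and $C=j$ would form a sequence violating the $O_P$ bounds. By passing to subsequences, we may assume that $p=O(s)$ or that $p/s\to\infty$.

From now on, $c,C$ depend only on $B,K$, and "w.h.p." means with probability tending to one. Note that
$$r\to0,\qquad \log(ep)\le sL,\qquad \log^2(ep)\le4sL^2=o(n).$$
A probabilistic bound that holds for every deterministic sequence of vectors or sets holds uniformly over such choices. It therefore also holds for choices that are independent of the sample concerned.

We use the following notation.

- $\|x\|_{(k)}$ is the Euclidean norm of the $k$ coordinates of $x$ that are largest in absolute value (all coordinates if $k>p$). For $k\ge s$, $\|x\|_{(k)}\le\sqrt{k/s}\,\|x\|_{(s)}$.
- $w(T)=E\sup_{v\in T}|v^\top G_0|$, where $G_0\sim N(0,\mathrm{Id})$.
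- $\chi(t)=e^{-|t|}-1+|t|$. This function is convex, and $\chi(t)\asymp\min(t^2,|t|)$.
- $b=\zeta^{-1/30}$.

**Proposition 4.** In each model, the eigenvalues of $\Gamma$ lie in $[c,C]$. The following hold for each deterministic $I$ with $|I|\asymp n$.

**(P1)** There are centered $Cb$-sub-Gaussian vectors $\xi_i=\xi(O_i)$ with $\|\operatorname{Cov}\xi-\Gamma\|_{\rm op}\to0$ such that $\Delta=g_I-|I|^{-1}\sum_{i\in I}\xi_i$ satisfies
$$\|\Delta\|_{(s)}=o_P(r),\qquad \max_{v\in V}|v^\top\Delta|=o_P(r).$$
Here $V$ is any deterministic set of unit vectors with $\log|V|=O(\log ep)$.

**(P2)** Let $T$ be a deterministic set of unit vectors with $w(T)=o(\sqrt n)$. Then w.h.p. $D_I(av)\ge c\chi(a)$ for all $v\in T$ and $a\ge0$.

**(P3)** There is a function $f\ge0$ with $Ef(v,O_i,O_l)^2\le C$ for all unit $v$ and all $i,l$ such that, w.h.p.,
$$D_I(av)\le\frac{a^2}{|I|^2}\sum_{i,l\in I}f(v,O_i,O_l)\qquad\text{for all unit }v\text{ and }0\le a\le1 .$$

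We prove this in Section 6. We first record some consequences.

Put $W=|I|^{-1/2}\sum_{i\in I}\xi_i$. Since $b^3r\to0$, a third-order Taylor expansion gives
$$Ee^{t v^\top W}\le\exp\{t^2(v^\top\Gamma v+o(1))/2\}, \tag{4}$$
uniformly over unit $v$ and $|t|=O(\sqrt{sL})$. Apply this to $V$ and to a $1/2$-net of the $s$-sparse unit vectors, which has size $e^{O(sL)}$. Together with (P1), we get
$$\|g_I\|_{(s)}=O_P(r),\qquad \max_{v\in V}|v^\top g_I|=O_P(r). \tag{5}$$
By (P3) and Markov's inequality,
$$D_I(u)=O_P(r^2)\quad\text{if }\|u\|_2=O_P(r)\text{ and }u\text{ is independent of the sample }I. \tag{6}$$

## 4. The large coordinates of the score

In this section we fix $I$, drop it from the notation, and write $n$ for $|I|$.

We need a direction that is aligned with the score and along which the loss is smooth. For the Cox loss, (P3) gives smoothness only along directions that depend little on each observation. We obtain such a direction by Gibbs sampling. This is the exponential mechanism of McSherry and Talwar [15], and we analyze it with Chatterjee's soft-maximum version of Lindeberg's method [16].

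**Lemma 5.** Let $\xi_i=\xi(O_i)$ be i.i.d., centered and $b_0$-sub-Gaussian. Let $V$ be a finite set of unit vectors, and let $0<H\le n$ satisfy $\log|V|\le H$. Given the data, draw $\hat v\in V$ with probabilities proportional to
$$\exp\Big(\gamma v^\top\sum_i\xi_i\Big),\qquad \gamma=b_0^{-1}(H/n)^{1/3}.$$
Then, with $G'\sim N(0,\operatorname{Cov}\xi)$,
$$E\,\hat v^\top W\ge E\max_{v\in V}v^\top G'-Cb_0\sqrt H\,(H/n)^{1/6}. \tag{7}$$
Moreover, for every $f\ge0$ and all $i,l$,
$$Ef(\hat v,O_i,O_l)\le C\max_{v\in V}\{Ef(v,O_i,O_l)^2\}^{1/2}. \tag{8}$$

*Proof.* By scaling, take $b_0=1$, so that $\gamma\le1$. Let $\langle\cdot\rangle_x$ denote the average over $V$ with weights proportional to $e^{\gamma v^\top x}$. For $F\ge0$, Jensen's inequality in the denominator gives
$$\langle F\rangle_{x+z}=\frac{\langle Fe^{\gamma v^\top z}\rangle_x}{\langle e^{\gamma v^\top z}\rangle_x}\le\big\langle F\,e^{\gamma(v-\langle v\rangle_x)^\top z}\big\rangle_x . \tag{9}$$
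Take $z=\sum_{j\in\{i,l\}}\xi_j$, and let $x$ be the sum of the other $\xi_j$. Condition on $x$ and apply Cauchy–Schwarz. Since $\|v-\langle v\rangle_x\|_2\le2$, this proves (8).

Now put $\Phi(x)=\gamma^{-1}\log\sum_ve^{\gamma v^\top x}$. A distribution on $V$ has entropy at most $H$, so
$$\max_vv^\top x\le\Phi(x)\le\langle v\rangle_x^\top x+H/\gamma .$$
The third derivative of $t\mapsto\Phi(x+tz)$ is $\gamma^2$ times a third central moment. Its absolute value is at most $8\gamma^2\langle|v^\top z|^3\rangle_{x+tz}$.

Let $z$ be independent of $x$ and distributed as $\xi$ or $G'$. By (9), this bound has expectation at most $C\gamma^2$ for $0\le t\le1$. Replace the $\xi_i$ one at a time by independent copies of $G'$. The first two moments match, so $E\Phi$ changes by at most $Cn\gamma^2$ in total. Hence
$$\sqrt n\,E\,\hat v^\top W\ge\sqrt n\,E\max_vv^\top G'-Cn\gamma^2-H/\gamma,$$
which is (7). ∎

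Assume for the rest of this section that $p/s\to\infty$. Then $q\asymp\sqrt L\to\infty$, and
$$e^{c(a'^2-a^2)}\le\Psi(a)/\Psi(a')\le e^{C(a'^2-a^2)}\qquad(0\le a\le a'). \tag{10}$$
Put $m_*=\lfloor\zeta^{1/4}n/L\rfloor$. Eventually $m_*\ge s$.

**Lemma 6.**

(a) For each fixed $x\ge0$, w.h.p.
$$\#\{j:\sqrt n|g_j|>xq\}\le s+\Psi(xq)e^{o(L)},$$
where the $o(L)$ term is deterministic. For $x>1$, this bound is eventually at most $2s$.

(b) Let $m$ be a deterministic integer with $s\le m\le\min(p,m_*)$, and let $\Psi(a)=m$. There is a random $m$-sparse unit vector $\hat v$ with
$$\sqrt{n/m}\;g^\top\hat v\ge a-o_P(\sqrt L),\qquad \sup_{0<t\le1}D(t\hat v)/t^2=O_P(1).$$

*Proof.* By (4), uniformly over $0\le t=O(\sqrt L)$,
$$\sum_jE\exp\{t(|W_j|-t)/\Gamma_{jj}\}\le\Psi(t)e^{o(L)}. \tag{11}$$

(a) By (P1), w.h.p. all but $s$ coordinates of $\sqrt n\,\Delta$ are bounded by a deterministic $o(\sqrt L)$. Apply Markov's inequality and (11) at $t=(xq-o(\sqrt L))_+$, and then use (10).

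(b) Let $A_k(x)$ be the average of the $k$ largest $|x_j|$, and let $G\sim N(0,\Gamma)$. We first show that
$$EA_m(G)\ge a-C. \tag{12}$$
Put $t=EA_m(G)+\sqrt{2\|\Gamma\|_{\rm op}}$. For $k\ge m$, the function $A_k$ is $k^{-1/2}$-Lipschitz and $A_k\le A_m$. Gaussian concentration gives
$$P\big(\#\{j:|G_j|>t\}\ge k\big)\le P(A_k(G)>t)\le e^{-k}.$$
Summing over $k$ gives $\sum_jP(|G_j|>t)\le2m$. On the other hand, integrating the normal density over an interval of length one standard deviation gives
$$\sum_jP(|G_j|>t)\ge\sqrt{2/\pi}\,\Psi(t+\bar\sigma).$$
Hence $\Psi(t+3\bar\sigma)\le e^{-2}\sqrt{2\pi}\,m<m$, which proves (12).

Apply Lemma 5 to the set $V$ of vectors with exactly $m$ nonzero entries, each equal to $\pm m^{-1/2}$. We may take $H=2mL$. Then $\max_Vv^\top x=\sqrt m\,A_m(x)$, and
$$b(H/n)^{1/6}\le C\zeta^{1/24-1/30}\to0 .$$
Since $\operatorname{Cov}\xi\succeq(1-o(1))\Gamma$, Jensen's inequality gives $EA_m(G')\ge(1-o(1))EA_m(G)$. So $X=\hat v^\top W/\sqrt m$ satisfies $EX\ge a-o(\sqrt L)$.

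Next fix $\epsilon>0$ and take $t=a+\epsilon\sqrt L$. We have
$$X\le A_m(W)\le t+m^{-1}\sum_j(|W_j|-t)_+ .$$
By (10) and (11), the expectation of the last term tends to zero. As $\epsilon$ is arbitrary, $E(X-a)_+=o(\sqrt L)$. Therefore
$$E(a-X)_+=a-EX+E(X-a)_+=o(\sqrt L).$$
Finally, $|\hat v^\top\Delta|\le\sqrt{m/s}\,\|\Delta\|_{(s)}=o_P(\sqrt{mL/n})$. This proves the first assertion. The second follows from (P3), (8) and Markov's inequality. ∎

## 5. Proofs of Theorems 1 and 2

For every $\beta$, optimality of $\hat\beta_I=\hat\beta_I(\lambda)$ gives
$$D_I(\hat\beta_I-\beta^*)+\lambda(\|\hat\beta_I\|_1-\|\beta\|_1)\le D_I(\beta-\beta^*)+g_I^\top(\hat\beta_I-\beta). \tag{13}$$
We also use
$$\|\beta+h\|_1-\|\beta\|_1\ge\|h\|_1-2\|\beta\|_0^{1/2}\|h\|_2 . \tag{14}$$

**Lemma 7.** Let $\tilde\beta$ be deterministic with $\|\tilde\beta-\beta^*\|_2=O(r)$. Let $\lambda>0$ be random with $\lambda\|\tilde\beta\|_0^{1/2}=O_P(r)$. If $p/s\to\infty$, assume also that $\sqrt{|I|}\,\lambda\ge(1+\eta)q$ w.h.p., for a fixed $\eta>0$. Then $u=\hat\beta_I(\lambda)-\beta^*$ satisfies
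$$\|u\|_2=O_P(r),\qquad D_I(u)=O_P(r^2),\qquad \|\hat\beta_I(\lambda)-\tilde\beta\|_1=O_P(\sqrt s\,r).$$
In the linear and logistic models, also $\|\hat\beta_I(\lambda)\|_0=O_P(s)$. If the hypotheses on $\lambda$ hold only on some event, the conclusions hold on that event.

*Proof.* Put $h=\hat\beta_I-\tilde\beta$. Suppose first that $p/s\to\infty$. By Lemma 6(a), w.h.p. all but $2s$ coordinates satisfy $|g_{I,j}|\le(1-\eta')\lambda$, for a fixed $\eta'>0$. Hence
$$g_I^\top h\le\|g_I\|_{(2s)}\|h\|_2+(1-\eta')\lambda\|h\|_1 .$$
Since $\lambda\ge c\lambda_s$, relations (5), (6), (13) and (14) give
$$D_I(u)+\lambda_s\|h\|_1\le O_P(r)\,(r+\|u\|_2). \tag{15}$$
If $p=O(s)$, then (15) holds as well, because $\|g_I\|_2=O_P(r)$ and $\lambda_s\|h\|_1\le O(r)\|h\|_2$.

Work on the event where the $O_P(r)$ factor in (15) is at most $Ar$, with $A$ large and fixed. If $\|u\|_2\ge r$, then $u/\|u\|_2$ belongs to the deterministic set $T$ of unit vectors of the form
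$$a(\tilde\beta-\beta^*)/r+z,\qquad |a|\le1,\quad\|z\|_1\le2A\sqrt s .$$
Here $\|z\|_2=O(1)$, so $w(T)=O(\sqrt{sL})=o(\sqrt n)$. By (P2), $c\chi(\|u\|_2)\le2Ar\|u\|_2$. Since $r\to0$, this forces $\|u\|_2\le CAr$. The other two bounds now follow from (15).

For the model size, we may assume $p/s\to\infty$. Fix an integer $A$. If $\|\hat\beta_I\|_0\ge(A+2)s$, the KKT conditions show that at least $As$ coordinates of $\nabla\ell_I(\hat\beta_I)+g_I$ have absolute value at least $\eta'\lambda$. By the sparse eigenvalue bound (F1) of Section 6, w.h.p.
$$As\,\eta'^2\lambda^2\le\frac C{|I|}\sum_{i\in I}\{\phi'(Z_i^\top\hat\beta_I)-\phi'(Z_i^\top\beta^*)\}^2\le2CD_I(u),$$
where $C$ does not depend on $A$. The last inequality uses $0\le\phi''\le1$. Since $D_I(u)=O_P(r^2)$, the upper limit of the probability of this event tends to zero as $A\to\infty$. ∎

We now prove the theorems. The cross-validation criterion enters only in Step 1. We treat (2) here and (3) in Section 7.

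### Step 1. The selected training fits are accurate

This step is standard; compare [2, 4]. Put $u_k(\lambda)=\hat\beta_{-k}(\lambda)-\beta^*$. We have $q\le\bar\sigma\sqrt{2L}$, and each training set has at least $(n-1)/2$ observations. So Lemma 7 applies at $\lambda_0$ with $\tilde\beta=\beta^\circ$, giving $\|u_k(\lambda_0)\|_2=O_P(r)$.

The vectors $u_k(\lambda)$ are independent of fold $k$. By (5) and (P2), uniformly over $\lambda\in\mathcal G$,
$$\ell_{I_k}(\hat\beta_{-k}(\lambda))-\ell_{I_k}(\beta^*)\ge c\chi(\|u_k(\lambda)\|_2)-O_P(r)\|u_k(\lambda)\|_2 .$$
By (5) and (6), the left side is $O_P(r^2)$ at $\lambda_0$. Comparing $\hat\lambda$ with $\lambda_0$ gives
$$\sum_k\chi(\|u_k(\hat\lambda)\|_2)\le O_P(r)\Big(r+\sum_k\|u_k(\hat\lambda)\|_2\Big). \tag{16}$$
Thus $\max_k\|u_k(\hat\lambda)\|_2=O_P(r)$.

In Steps 2 and 3, $g$ and $D$ refer to the first training sample, whose size is $n'$. Put
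$$h=\hat\beta_{-1}(\hat\lambda)-\beta^\circ .$$
Then $\|h\|_2=O_P(r)$, and $\|h\|_0\le Jn+s$ by (1).

### Step 2. The selected penalty is not too small

This step proves Theorem 2. Assume $p/s\to\infty$. Fix $\eta\in(0,1)$, and then a small $\epsilon\in(0,\eta/3)$. There are finitely many levels $a=i\epsilon q\le(1-\eta)q$ with $i=0,1,\dots$. It suffices to show that each event
$$\mathcal E=\{a<\sqrt{n'}\,\hat\lambda\le a+\epsilon q\}$$
has probability tending to zero.

Take $m=\min(\lfloor\Psi(a+3\epsilon q)\rfloor,m_*)\ge s$, and let $\hat v$ be given by Lemma 6(b). On $\mathcal E$, w.h.p.,
$$g^\top\hat v-\hat\lambda\|\hat v\|_1\ge\nu:=\epsilon q\sqrt{m/n'} .$$
Here $\nu\to0$ and $\nu^2\asymp r^2m/s$. Apply (13) with $\beta=\beta^\circ+t\hat v$, and use (14):
$$t\nu-D(\beta^\circ-\beta^*+t\hat v)\le g^\top h-\hat\lambda\|h\|_1+2\hat\lambda\sqrt s\,\|h\|_2 . \tag{17}$$

*The left side of (17).* By convexity, (6) and Lemma 6(b), for $0\le t\le1/2$,
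$$D(\beta^\circ-\beta^*+t\hat v)\le\tfrac12D(2(\beta^\circ-\beta^*))+\tfrac12D(2t\hat v)\le O_P(r^2)+\kappa t^2,$$
where $1\le\kappa=O_P(1)$. With $t=\nu/(2\kappa)$, the left side is at least $\nu^2/(4\kappa)-O_P(r^2)$.

*The right side of (17).* A coordinate contributes positively to $g^\top h-\hat\lambda\|h\|_1$ only if $h_j\ne0$ and $|g_j|>\hat\lambda$. By Lemma 6(a), w.h.p. there are at most
$$d=s+\min\{\Psi(a)e^{o(L)},Jn\}$$
such coordinates. Also $\hat\lambda=O(\lambda_s)$ on $\mathcal E$. So the right side is at most
$$\sqrt{d/s}\,\|g\|_{(s)}\|h\|_2+O_P(r^2)=O_P(r^2)\sqrt{d/s}.$$

Combining the two bounds gives $m^2/(sd)\le O_P(1)$ on $\mathcal E$. This ratio is deterministic. By (10),
$$\Psi(a)\ge se^{c\eta L},\qquad \Psi(a+3\epsilon q)\ge\Psi(a)e^{-C\epsilon L}.$$
Also $m_*^2/(sJn)\asymp\zeta^{-1/2}$. Considering the two possible values of $m$ separately, we obtain
$$\frac{m^2}{sd}\ge c\min\big\{e^{(c\eta-2C\epsilon-o(1))L},\ \zeta^{-1/2}\big\}.$$
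This tends to infinity when $\epsilon$ is small enough in terms of $\eta$. Hence $P(\mathcal E)\to0$. Since $n/n'\to K/(K-1)$, Theorem 2 follows.

### Step 3. The selected penalty causes little bias

When the signal is weak, $\hat\lambda$ may be very large. We therefore use a shrunken comparison vector.

Given $\delta>0$, choose a fixed $A$ such that $\mathcal A=\{\|h\|_2\le Ar/2\}$ eventually has probability at least $1-\delta$. We construct a deterministic $\tilde\beta$, supported in $S=\operatorname{supp}\beta^\circ$, such that
$$\|\tilde\beta-\beta^\circ\|_2\le Ar,\qquad \hat\lambda\|\tilde\beta\|_0^{1/2}=O_P(r)\ \text{ on }\mathcal A. \tag{18}$$

If $\|\beta^\circ\|_2\le Ar$, take $\tilde\beta=0$. Otherwise choose $\mu>0$ such that the vector $z_j=\operatorname{sign}(\beta_j^\circ)\min(|\beta_j^\circ|,\mu)$ has norm $Ar$. Put $\tilde\beta=\beta^\circ-z$. Then $\mu\|\tilde\beta\|_0^{1/2}\le Ar$.

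The vector $z/\mu$ is supported in $S$ and is a subgradient of $\|\cdot\|_1$ at $\tilde\beta$. So, on $\mathcal A$,
$$\|\hat\beta_{-1}(\hat\lambda)\|_1-\|\tilde\beta\|_1\ge\frac{z^\top(z+h)}\mu+\|h_{S^c}\|_1\ge\frac{A^2r^2}{2\mu}+\|h_{S^c}\|_1 .$$
Moreover,
$$g^\top(z+h)\le\|g\|_{(2s)}\|z+h\|_2+s^{-1/2}\|g\|_{(s)}\|h_{S^c}\|_1 .$$
Thus (13) with $\beta=\tilde\beta$, together with (5) and (6), gives
$$\frac{\hat\lambda A^2r^2}{2\mu}+\big(\hat\lambda-s^{-1/2}\|g\|_{(s)}\big)\|h_{S^c}\|_1\le O_P(r^2).$$
Either $\hat\lambda\sqrt s\le\|g\|_{(s)}=O_P(r)$, or $\hat\lambda\le O_P(1)\mu$. Both cases give (18).

### Step 4. The refit

If $p/s\to\infty$, Step 2 shows that $\sqrt n\,\hat\lambda\ge(1+\eta)q$ w.h.p., for any fixed $0<\eta<\sqrt{K/(K-1)}-1$. If $p=O(s)$, no lower bound on $\hat\lambda$ is needed.

By (18), Lemma 7 applies to the full sample on $\mathcal A$. Also $\|\tilde\beta-\beta^\circ\|_1\le A\sqrt s\,r$. Since $\delta$ is arbitrary, Theorem 1 follows for criterion (2). ∎

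## 6. Proof of Proposition 4

Again write $n$ for $|I|$. We use four standard facts; see [17] for the tools named. Let $U_i$ be i.i.d. and $C$-sub-Gaussian.

**(F1)** For $k\le p$, w.h.p. $\sum_i(v^\top U_i)^2\le C\{n+k\log(ep/k)\}\|v\|_2^2$ for all $k$-sparse $v$. This follows from Bernstein's inequality and a net. Splitting $v$ into sorted blocks of size $s$ gives $\sum_i(v^\top U_i)^2\le Cn(\|v\|_2+\|v\|_1/\sqrt s)^2$ for all $v$.

**(F2)** $E\sup_{v\in T}\big|n^{-1}\sum_i|v^\top U_i|-E|v^\top U_1|\big|\le Cw(T)/\sqrt n$. This follows from symmetrization, contraction and Talagrand's comparison inequality.

**(F3)** Suppose that, for each $v\in V$, the variables $X_{1v},\dots,X_{nv}$ are independent with bounded $\psi_2$ norms. Then $E\max_v\sum_iX_{iv}^4\le C\{n+\log^2(2|V|)\}$. To see this, dominate $|X_{iv}|$ stochastically by $C(1+|G_i|)$ with standard normal $G_i$, and use Gaussian concentration for the $\ell_4$ norm.

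**(F4)** If $X\ge0$ and $\Theta$ have bounded $\psi_2$ norms and $EX^2\ge c$, then $E[Xe^{-|\Theta|}]\ge c'$. Indeed, $(EX^2)^2\le E[Xe^{-|\Theta|}]\,E[X^3e^{|\Theta|}]$.

**A reduction for (P1).** Enlarge $V$ to contain the coordinate vectors. It suffices to find $Q_v\ge0$ such that
$$E\exp(t\,nv^\top\Delta-t^2Q_v/2)\le1\quad(t\in\mathbb R),\qquad \max_{v\in V}Q_v=o_P(n). \tag{19}$$
Indeed, choose $\epsilon_n\to0$ such that $\Omega=\{\max_vQ_v\le n\epsilon_n^2/2\}$ holds w.h.p. The vector $X=\sqrt n\,\Delta/\epsilon_n$ satisfies $P((v^\top X)^2>x,\Omega)\le2e^{-x}$. A union bound handles the maximum over $V$. For the other claim,
$$E\,1_\Omega\|X\|_{(s)}^2\le sL+\sum_jE\,1_\Omega(X_j^2-L)_+\le2sL .$$
The first part of (19) will follow from the inequality
$$e^{x-x^2/2}\le1+x+x^2/2, \tag{20}$$
as in the self-normalized bounds of Bercu and Touati [18].

### Linear and logistic models

Put $\theta=Z^\top\beta^*$ and $U=\phi''(\theta)Z$. Since $\phi''(\theta)\ge e^{-|\theta|}/4$, fact (F4) gives $E|v^\top U|\ge c$ for unit $v$. In the logistic model, this yields $v^\top\Gamma v\ge E(v^\top U)^2\ge c$. The other eigenvalue bounds follow from the assumptions and Cauchy–Schwarz.

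We have $\phi''(\theta+x)\ge\phi''(\theta)e^{-|x|}$ and $\phi''\le1$. Integrating twice and using the convexity of $\chi$ gives
$$\chi\Big(\frac an\sum_i|v^\top U_i|\Big)\le D(av)\le\frac{a^2}{2n}\sum_i(v^\top Z_i)^2 .$$
This proves (P3). With (F2), it also proves (P2).

For (P1) in the logistic model, take $\xi=Z\varepsilon$, so that $\Delta=0$.

In the linear model, let $\xi$ be the centered version of $Z\varepsilon1\{|\varepsilon|\le b\}$. Put $\varepsilon'=\varepsilon1\{|\varepsilon|>b\}$. Then $E\varepsilon'^4\le B/b\to0$, which gives the covariance claim. The quantity $nv^\top\Delta$ is the sum of the centered versions $X_{iv}$ of $\varepsilon_i'v^\top Z_i$. By (20), the first part of (19) holds with $Q_v=\sum_i(X_{iv}^2+EX_{iv}^2)$. The second part follows from (F3) and
$$\frac1n\sum_i\varepsilon_i'^2(v^\top Z_i)^2\le\Big(\frac1n\sum_i\varepsilon_i'^4\Big)^{1/2}\Big(\frac1n\sum_i(v^\top Z_i)^4\Big)^{1/2}.$$

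### Cox model

Write
$$R=\frac1n\sum_i\omega_i,\qquad w_i=\frac{\omega_i}{nR},\qquad \bar Z=\sum_iw_iZ_i,\qquad \bar N=\sum_iN_i,\qquad dM_i=dN_i-\omega_i\,d\Lambda_0,$$
with $w_i=0$ when $R=0$. Then
$$g=\frac1n\sum_i\int(Z_i-\bar Z)\,dM_i,\qquad D(u)=\frac1n\int d_t(u)\,d\bar N(t),\qquad d_t(u)=\log\sum_iw_ie^{u^\top(Z_i-\bar Z)} .$$

The variable $\theta(t)$ has bounded $\psi_2$ norm. By (F4), $E\omega(t)\ge c$. Hence $X_{iv}(t)=v^\top(Z_i(t)-\bar z(t))$ has bounded $\psi_2$ norm. Also $E[Y_iX_{iv}^2]\ge B^{-2}$. By (F4) and Cauchy–Schwarz, $c\le E[\omega_iX_{iv}^2]\le C$. This gives the eigenvalue bounds for $\Gamma$.

Let $\iota(t)$ be the predictable indicator of $\{n^{-1}\sum_iY_i(t)\ge1/(2B)\}$. W.h.p. $\iota\equiv1$. By Cauchy–Schwarz,
$$\iota/R\le4B^2\,n^{-1}\sum_ie^{-\theta_i}. \tag{21}$$

**(P3).** Let $0\le a\le1$. We have $e^{ax}-1-ax\le a^2e^{|x|}$. When $\iota(t)=1$, Jensen's inequality and (21) therefore give
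$$d_t(av)\le a^2\sum_lw_le^{2|v^\top Z_l|}\le\frac{4B^2a^2}n\sum_le^{2|\theta_l|+4|v^\top Z_l|}.$$
Take $f(v,O_i,O_l)=4B^2\int e^{2|\theta_l|+4|v^\top Z_l|}dN_i$. Since $N_i$ has at most one jump,
$$Ef^2=16B^4\int E\big[e^{4|\theta_l|+8|v^\top Z_l|}\omega_i\big]\,d\Lambda_0\le C .$$

**(P2).** Put $\kappa_t(v)=\sum_iw_i|v^\top(Z_i-\bar Z)|$. Since $e^x-1-x\ge\chi(x)$, Jensen's inequality gives
$$d_t(av)\ge\log\{1+\chi(a\kappa_t(v))\}.$$
Pair the observations, and set $U_i=\min(\omega_{2i-1},\omega_{2i},1)(Z_{2i-1}-Z_{2i})$. By the triangle inequality,
$$\kappa_t(v)\ge\frac1{nR}\sum_{i\le n/2}|v^\top U_i|.$$
We have $E[Y_1Y_2\{v^\top(Z_1-Z_2)\}^2]\ge2B^{-3}$, so (F4) gives $E|v^\top U_i|\ge c$.

Call $t$ *bad* if $\inf_{v\in T}\kappa_t(v)<c_1$, where $c_1$ is a small constant. This condition is predictable. By (F2), and Chebyshev's inequality for $R(t)$, we have $\sup_tP(t\text{ is bad})\to0$. Hence
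$$E\,\frac1n\int1_{\rm bad}\,d\bar N=\int E[1_{\rm bad}R]\,d\Lambda_0\to0 .$$
Also $\bar N(\tau)\ge cn$ w.h.p., because $EN(\tau)\ge c$. So w.h.p. $D(av)\ge ca^2$ for all $v\in T$ and $0\le a\le1$. Convexity gives $D(av)\ge ca$ for $a\ge1$.

**(P1).** Take
$$\xi_i=\int1\{\omega_i\le b\}(Z_i-\bar z)\,dM_i .$$
This vector is centered. Its covariance is the integral defining $\Gamma$, restricted to $\{\omega\le b\}$, and so differs from $\Gamma$ by $o(1)$ in operator norm.

For all $k\ge1$,
$$E\Big(\int|X_{iv}|\,dN_i\Big)^k=\int E[|X_{iv}|^k\omega_i]\,d\Lambda_0\le(C\sqrt k)^k. \tag{22}$$
The compensator part of $v^\top\xi_i$ is bounded by $b\int|X_{iv}|\,d\Lambda_0$. Thus $\xi_i$ is $Cb$-sub-Gaussian.

Now $nv^\top\Delta=\sum_i\int H_i\,dM_i$, where
$$H_i=v^\top(\bar z-\bar Z)+1\{\omega_i>b\}X_{iv}.$$
Put $Q_v=\sum_i\int H_i^2(dN_i+\omega_i\,d\Lambda_0)$. For $F_i=tH_i-t^2H_i^2/2$ with $t\in\mathbb R$ fixed, the process
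$$\exp\Big\{\sum_i\int F_i\,dN_i-\sum_i\int(e^{F_i}-1)\omega_i\,d\Lambda_0\Big\}$$
is a nonnegative local martingale. With (20), this proves the first part of (19). It remains to bound the contributions of the two terms of $H_i$ to $\max_vQ_v/n$.

*First term.* The variables $\omega_iX_{iv}$ are centered. Symmetrization gives
$$E\max_v\Big(\frac1n\sum_i\omega_iX_{iv}\Big)^4\le\frac{C\log^2(2|V|)}{n^2}\,E\max_v(\omega_1X_{1v})^4\le\frac{C\log^4(2|V|)}{n^2}.$$
After inserting $\iota$, the expected contribution is at most a constant times
$$\int E\Big[\frac\iota R\max_v\Big(\frac1n\sum_i\omega_iX_{iv}\Big)^2\Big]d\Lambda_0=O\Big(\frac{\log^2(ep)}n\Big)\to0 .$$
Here we used (21) and Cauchy–Schwarz.

*Second term.* By Cauchy–Schwarz, its jump part is at most
$$\Big(\frac1n\sum_i\int1\{\omega_i>b\}dN_i\Big)^{1/2}\Big(\max_v\frac1n\sum_i\Big(\int|X_{iv}|dN_i\Big)^4\Big)^{1/2},$$
and its compensator part is at most
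$$\Big(\frac1n\sum_i\int1\{\omega_i>b\}\omega_i^2\,d\Lambda_0\Big)^{1/2}\Big(\int\max_v\frac1n\sum_iX_{iv}^4\,d\Lambda_0\Big)^{1/2}.$$
In both products, the first factor is $o_P(1)$ because $b\to\infty$. The second factor is $O_P(1)$ by (F3) and (22). This proves (19). ∎

## 7. The Verweij–van Houwelingen criterion

Assume baseline covariates and $\log n\le BsL$. We only need to prove (16) for criterion (3).

Fix $k$. Call the fold $I_k$ group 1 and its complement group 0. Write $\sum^a$ for a sum over group $a$, and put $R^a(t)=n^{-1}\sum^a_l\omega_l(t)$. These functions are nonincreasing. So w.h.p.
$$c_0\le R^a\le C\ \text{ on }[0,\tau],\qquad n^{-1}\sum_le^{2\theta_l}\le C,$$
for a constant $c_0>0$. We work on this event.

Let $t_1<t_2<\cdots$ be the failure times, and let $y_i\in\{0,1\}$ be the group of the $i$th failure. Put
$$\pi_i=\frac{R^1(t_i)}{R^0(t_i)+R^1(t_i)},\qquad \epsilon_i=y_i-\pi_i .$$
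Given $u$, let $x_l=u^\top Z_l$, and let $x^a$ be the subvector for group $a$. Define
$$h_i^a=\log\frac{\sum_l^a\omega_l(t_i)e^{x_l}}{\sum_l^a\omega_l(t_i)},\qquad h_i=h_i^1-h_i^0,\qquad \rho=\frac{\|x^0\|_2}{\sqrt n}+\|x^1\|_\infty .$$

Evaluate the $k$th summands of (3) and (2) at $\beta^*+u$, and subtract their values at $\beta^*$. Direct expansion shows that the first result exceeds the second by
$$X(u)=\sum_i\psi_i-\sum_i\epsilon_ih_i,\qquad \psi_i=\log(1-\pi_i+\pi_ie^{h_i})-\pi_ih_i\asymp\chi(h_i).$$
So (16) follows once we show
$$X(u_k(\lambda))\ge-O_P(nr)(r+\|u_k(\lambda)\|_2)\ \text{ uniformly on }\mathcal G,\qquad X(u_k(\lambda_0))\le O_P(nr^2). \tag{23}$$

**A bound for monotone sequences.** Let $\alpha$ be one of the three bounded predictable processes $1$, $1/(R^0\vee c_0)$ and $1/(R^1\vee c_0)$. The sums $\sum_{i\le j}\alpha(t_i)\epsilon_i$, held constant after the last failure, form a martingale with bounded increments. For $i\le n$, put
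$$\mu_i=\max_\alpha\sup_{j\ge i}\frac1j\Big|\sum_{l\le j}\alpha(t_l)\epsilon_l\Big| .$$
This sequence is bounded and nonincreasing. Doob's inequality on dyadic blocks gives $E\mu_i^2\le C/i$. Hence
$$\sum_i\mu_i=O_P(\sqrt n),\qquad \sum_i\mu_i^2=O_P(\log n),\qquad \#\{i:\mu_i>c'\}=O_P(1) \tag{24}$$
for each fixed $c'>0$. The $j$th partial sum is bounded by $j\mu_j\le\sum_{i\le j}\mu_i$. Summation by parts therefore gives
$$\Big|\sum_i\alpha(t_i)\epsilon_if_i\Big|\le\sum_i\mu_if_i \tag{25}$$
simultaneously for all nonnegative nonincreasing sequences $(f_i)$.

**A bound that is uniform in $u$.** Write $h_i^a=m_i^a+d_i^a$, where $m_i^a$ is the mean of $x_l$ over group $a$ with weights $\omega_l(t_i)$. Then $d_i^a\ge0$, and $|m_i^a|\le C\rho$ by Cauchy–Schwarz.

The sequence $R^a(t_i)d_i^a$ is nonincreasing. To see this, put $\Omega_A=\sum_{l\in A}e^{\theta_l}$ and consider the set function
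$$A\mapsto\Omega_A\log\Big(\Omega_A^{-1}\sum_{l\in A}e^{\theta_l+x_l}\Big)-\sum_{l\in A}e^{\theta_l}x_l .$$
By concavity of the logarithm, it is nonnegative and superadditive on disjoint sets. So it decreases as the risk set shrinks.

Splitting $x_l$ into positive and negative parts also writes $R^a(t_i)m_i^a$ as a difference of two nonincreasing sequences with values in $[0,C\rho]$. Finally, $d_i^1\le2\rho$ and $d_i^0\le|h_i|+C\rho$. Thus (25), with $\alpha=1/R^a$, gives
$$\Big|\sum_i\epsilon_ih_i\Big|\le C\sum_i\mu_i(|h_i|+\rho).$$
When $\mu_i$ is below a small constant, $C\mu_i|h_i|\le\psi_i+C'\mu_i^2$. For the other indices, use $|h_i|\le\sqrt n\,\rho$. By (24), uniformly in $u$,
$$-O_P(1)(\log n+\sqrt n\,\rho)\le X(u)\le2\sum_i\psi_i+O_P(1)(\log n+\sqrt n\,\rho). \tag{26}$$

**The first part of (23).** Take $u=u_k(\lambda)$. It is independent of group 1, so, uniformly on $\mathcal G$,
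$$\|x^1\|_\infty\le O_P\big(\sqrt{\log(n|\mathcal G|)}\big)\|u\|_2=O_P(\sqrt n\,r)\|u\|_2 .$$
By (1), $u$ is the sum of the deterministic vector $\beta^\circ-\beta^*$ and an $(n+s)$-sparse vector. So (F1) gives $\|x^0\|_2\le O_P(\sqrt{nL})(r+\|u\|_2)$. Therefore
$$\log n+\sqrt n\,\rho\le O_P(nr)(r+\|u\|_2),$$
and (26) gives the claim.

**The second part of (23).** Take $u=u_k(\lambda_0)$. It remains to prove $\sum_i\chi(h_i)=O_P(nr^2)$.

By independence and Markov's inequality,
$$\max_i|h_i^1|\le\frac Cn\sum\nolimits_l^1e^{\theta_l}(e^{|x_l|}-1)=O_P(r).$$
By Lemma 7 and (F1), $\|x^0\|_2=O_P(\sqrt n\,r)$, so $\max_i|m_i^0|=O_P(r)$. It now suffices to show $\sum_if_i=O_P(nr^2)$, where $f_i=R^0(t_i)d_i^0$. By (25),
$$\sum_i(c-\mu_i)f_i\le\sum_i(1-y_i)f_i\le CnD_{-k}(u)=O_P(nr^2).$$
Only $O_P(1)$ indices have $\mu_i>c/2$. Each of them satisfies $f_i\le C\|x^0\|_\infty=O_P(\sqrt n\,r)$, and $\sqrt n\,r\le nr^2$. This proves (23) and completes the proof of Theorem 1. ∎

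## 8. Proof of Theorem 3

Here $q=\sqrt{2\log(p/s)}$, and we take $\beta^\circ=\beta^*$.

**The error above the threshold.** Let $I$ be a training set or the full sample. Let $\lambda=O_P(\lambda_s)$ be random, with $\sqrt{|I|}\,\lambda\ge(1+\eta)q$ w.h.p. We claim that $u=\hat\beta_I(\lambda)-\beta^*$ satisfies
$$\|u\|_2=\sqrt s\,\lambda+o_P(r). \tag{27}$$

By Lemma 7, $\|u\|_2=O_P(r)$, and $U=\operatorname{supp}\hat\beta_I(\lambda)$ has size $O_P(s)$. In particular, the signs on $S$ are correct w.h.p. By the restricted isometry property of Gaussian matrices, the sample Gram matrix on $U$ is $\mathrm{Id}+o_P(1)$ in operator norm. The KKT conditions therefore give, in $\ell_2$,
$$u_U=(g_I)_U-\lambda\operatorname{sign}(\hat\beta_I(\lambda))_U+o_P(r).$$
We have $\|(g_I)_S\|_2=O_P(\sqrt{s/n})=o_P(r)$, so $\|u_S\|_2=\sqrt s\,\lambda+o_P(r)$. Taking the inner product with $u_{U\setminus S}$ gives
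$$\|u_{U\setminus S}\|_2\le\|(|g_I|-\lambda)_+\|_2+o_P(r).$$
Given the noise, the coordinates of $g_I$ are i.i.d. centered Gaussians with variance $(1+o_P(1))/|I|$. The Gaussian tail bound gives $\|(|g_I|-\lambda)_+\|_2^2=o_P(s/n)$. This proves (27).

**The selected penalty.** In Step 3, the signal assumption eventually gives $\mu=A\lambda_s$ and $\|\tilde\beta\|_0=s$. Thus $\hat\lambda=O_P(\lambda_s)$.

Since $\log|\mathcal G|=o(sL)$, Gaussian and chi-square tail bounds give, uniformly on $\mathcal G$,
$$\ell_{I_k}(\hat\beta_{-k}(\lambda))-\ell_{I_k}(\beta^*)=(\tfrac12+o_P(1))\|u_k(\lambda)\|_2^2+o_P(r)\|u_k(\lambda)\|_2 .$$
Apply (27) on the training sets, both at $\max\{\hat\lambda,(1+2\eta)\lambda_K\}$ and at a grid point $(1+\eta+o(1))\lambda_K$. The second value has the smaller error by a fixed factor. Hence $P(\hat\lambda>(1+2\eta)\lambda_K)\to0$.

Together with Theorem 2, this gives $\hat\lambda/\lambda_K\to1$. Applying (27) to the full sample gives the error formula.

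**Support recovery.** We use the primal–dual witness argument [19]. Let $\mathbf Z$ be the design matrix, $\boldsymbol\varepsilon$ the noise vector, and $\hat\Sigma=\mathbf Z^\top\mathbf Z/n$. Consider the vector supported on $S$ with coordinates
$$\beta_S^*+\hat\Sigma_{SS}^{-1}\big(g_S-\hat\lambda\operatorname{sign}\beta_S^*\big).$$
It lies within $O_P(r)$ of $\beta^*$, so its signs are correct w.h.p. Its residual is
$$e=P_S^\perp\boldsymbol\varepsilon+\hat\lambda\,\mathbf Z_S\hat\Sigma_{SS}^{-1}\operatorname{sign}\beta_S^*,$$
where $P_S^\perp$ projects onto the orthogonal complement of the columns in $S$.

For a Gaussian design, the Lasso solution is almost surely unique. So, up to an event of vanishing probability, $\operatorname{supp}\hat\beta=S$ exactly when $\max_{j\notin S}|\mathbf Z_j^\top e|/n\le\hat\lambda$.

The vectors $P_S^\perp\boldsymbol\varepsilon$ and $\mathbf Z_S\hat\Sigma_{SS}^{-1}\operatorname{sign}\beta_S^*$ are independent of the columns outside $S$. Their norms are $(1+o_P(1))\sqrt n$ and $O_P(\sqrt{ns})$, respectively. Since $\hat\lambda\sqrt s=o_P(1)$,
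$$\max_{j\notin S}|\mathbf Z_j^\top e|/n=(1+o_P(1))\sqrt{2\log p/n}.$$
Finally,
$$\frac{\hat\lambda^2}{2\log p/n}\to\frac{K(1-\alpha)}{K-1}$$
in probability. This limit exceeds $1$ when $\alpha<1/K$ and is below $1$ when $\alpha>1/K$. ∎

## References

1. J. Huang, T. Sun, Z. Ying, Y. Yu and C.-H. Zhang. Oracle inequalities for the lasso in the Cox model. *Ann. Statist.* 41 (2013), 1142–1165.
2. D. Chetverikov, Z. Liao and V. Chernozhukov. On cross-validated Lasso in high dimensions. *Ann. Statist.* 49 (2021), 1300–1317.
3. D. Chetverikov and J. R.-V. Sørensen. Selecting penalty parameters of high-dimensional M-estimators using bootstrapping after cross-validation. arXiv:2104.04716.
4. G. Lecué and C. Mitchell. Oracle inequalities for cross-validation type procedures. *Electron. J. Stat.* 6 (2012).
5. D. Homrighausen and D. J. McDonald. Risk-consistency of cross-validation with lasso-type procedures. arXiv:1308.0810.
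6. S. Chatterjee and J. Jafarov. Prediction error of cross-validated Lasso. arXiv:1502.06291.
7. L. Miolane and A. Montanari. The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. arXiv:1811.01212.
8. P. C. Bellec, G. Lecué and A. B. Tsybakov. Slope meets Lasso: improved oracle bounds and optimality. *Ann. Statist.* 46 (2018).
9. P. C. Bellec. The noise barrier and the large signal bias of the Lasso and other convex estimators. arXiv:1804.01230.
10. G. Lecué and Z. Shang. Sharp convergence rate of the estimation error of LASSO via the Feature Space Decomposition method. arXiv:2610.30622.
11. P. J. M. Verweij and H. C. van Houwelingen. Cross-validation in survival analysis. *Stat. Med.* 12 (1993).
12. B. Dai and P. Breheny. Cross validation approaches for penalized Cox regression. arXiv:1905.10432.
13. W. Su and E. Candès. SLOPE is adaptive to unknown sparsity and asymptotically minimax. *Ann. Statist.* 44 (2016).
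14. *Asymptotic theory of K-fold cross-validation in Lasso and the validity of bootstrap.* arXiv:2507.12457.
15. F. McSherry and K. Talwar. Mechanism design via differential privacy. *FOCS* (2007).
16. S. Chatterjee. A simple invariance theorem. arXiv:math/0508213.
17. R. Vershynin. *High-Dimensional Probability.* Cambridge University Press, 2018.
18. B. Bercu and A. Touati. Exponential inequalities for self-normalized martingales with applications. *Ann. Appl. Probab.* 18 (2008).
19. M. J. Wainwright. Sharp thresholds for high-dimensional and noisy sparsity recovery using $\ell_1$-constrained quadratic programming (Lasso). *IEEE Trans. Inform. Theory* 55 (2009).
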